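\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\Ex{{\mathbb E}}
\def\F{{\mathcal F}}
\def\dist{{\rm dist}}
\def\pr{{\rm pr}}
\def\SL{{\rm SL}}
\def\hth{{\hat\theta}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newenvironment{Proof}[0]
{\medskip \noindent {\it Proof.} \ }{\ \hfill $\Box$\medskip}

\begin{document}
\title{Diophantine type of typical points on self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In Diophantine approximation, typical points of a self-similar measure behave like typical points of Lebesgue measure. We prove this for a large class of non-conformal self-affine measures on $\R^d$: almost every point has an equidistributed diagonal orbit in the space of lattices. Hence almost no point is badly approximable or Dirichlet improvable. For $d=2,3$ the result covers every strongly irreducible, proximal and strongly separated self-affine measure of dimension at least one, for every choice of approximation weights. The proof turns the local fibres of a self-affine set into orbits of a unipotent flow.
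\end{abstract}
\maketitle

\section{Introduction}
How well can a typical point of a fractal be approximated by rational vectors? One expects the same answer as for Lebesgue measure \cite{KLW}, and for self-similar measures this is now known. Einsiedler, Fishman and Shapira \cite{EFS} proved that badly approximable points form a null set for the Cantor measure, and for measures of positive dimension on the two-torus which are ergodic for multiplication by an integer or for a hyperbolic automorphism. Simmons and Weiss \cite{SW} showed that almost every point of a non-degenerate self-similar measure is \emph{generic}, which means that its diagonal orbit in the space of lattices is equidistributed. B\'enard, He and Zhang \cite{BHZ} established Khintchine's dichotomy for self-similar measures.

Much less is known for self-affine measures. The method of \cite{SW} needs a random walk which stays close to the diagonal orbit. For non-conformal maps, walk and orbit separate at linear speed. Prohaska, Sert and Shi \cite{PSS} treat self-affine sponges by changing the flow: they study weighted approximation, with weights dictated by the contraction ratios. Khalil, Luethi and Weiss \cite{KLuW} allow other weights, for systems of rational homotheties. To our knowledge, it has been open whether badly approximable points form a null set for strongly irreducible, non-conformal self-affine measures.

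Here we solve this problem for measures of dimension at least one, under the hypotheses which are customary in dimension theory, and we obtain genericity as well. The starting point is the discovery of Bandt and K\"aenm\"aki \cite{BK} that a magnified self-affine Cantor set falls into parallel line segments; see \cite{KKR,Ke} for later developments. The diagonal flow acts on $\R^d$ as a magnification, and line segments become pieces of unipotent orbits. So non-conformality, which obstructs the random walk, gives access to Ratner's theorem.\smallskip

\emph{Basic definitions.} Let $d\ge2$ and $J=\{1,...,m\}$. For $j\in J$ let $f_j(x)=A_jx+b_j$, where $A_j$ is an invertible $d\times d$ matrix with $\|A_j\|<1$. Let $E=\bigcup_j f_j(E)$ be the attractor and $\pi:J^\infty\to E$ the address map. A probability vector $p$ with positive entries defines a Bernoulli measure $\P$ on $J^\infty$, and its image $\mu$ under $\pi$ is the \emph{self-affine measure}. By the dimension of a measure we mean the infimum of the Hausdorff dimensions of Borel sets of positive measure.

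For a word $w=j_1...j_n$ put $f_w=f_{j_1}\circ...\circ f_{j_n}$ and $A_w=A_{j_1}\cdots A_{j_n}$. Let $[w]\subset J^\infty$ be the cylinder of $w$, and let $\alpha_1(w)\ge...\ge\alpha_d(w)$ be the singular values of $A_w$. The prefix of length $n$ of an address $\omega$ is written $\omega|n$. The Lyapunov exponents $0<\chi_1\le...\le\chi_d$ are the almost sure limits of $-\frac1n\log\alpha_i(\omega|n)$.\smallskip

\emph{Generic points.} Let $G=\SL_{d+1}(\R)$ and $\Gamma=\SL_{d+1}(\Z)$. Then $X=G/\Gamma$ is the space of unimodular lattices, with Haar probability measure $m_X$. For \emph{weights} $r=(r_1,...,r_d)$ with $r_i>0$ and $\sum r_i=1$ put
\[ a_t={\rm diag}(e^{r_1t},...,e^{r_dt},e^{-t}),\qquad u(x)=\begin{pmatrix}I_d&x\\0&1\end{pmatrix}.\]
We call $x\in\R^d$ \emph{generic} for $r$ and a base point $y_0\in X$ if
\[ \lim_{T\to\infty}\frac1T\int_0^T\varphi(a_tu(x)y_0)\,dt=\int\varphi\,dm_X\qquad\mbox{for all }\varphi\in C_c(X).\]
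Classical approximation corresponds to $r_i=1/d$ and $y_0=\Z^{d+1}$.

The point $x$ is \emph{badly approximable} if $\inf_{n\ge1}\max_i n^{r_i}\dist(nx_i,\Z)>0$. It is \emph{Dirichlet improvable} if, for some $c<1$ and all large $N$, there is an integer $1\le n\le N$ with $\dist(nx_i,\Z)\le cN^{-r_i}$ for all $i$. In both cases the orbit $a_tu(x)\Z^{d+1}$ eventually avoids a nonempty open set \cite{Da,KW}. Thus a point which is generic for $y_0=\Z^{d+1}$ has neither property.\smallskip

\emph{Fibre measures.} Suppose $\chi_1<\chi_2$. For each word $w$ choose unit vectors $\theta_w,\zeta_w$ with $A_w\zeta_w=\alpha_1(w)\theta_w$. A typical small piece $f_w(E)$ is very close to a segment of direction $\theta_w$, and the position of $f_w(x)$ on that segment is given by $\langle x,\zeta_w\rangle$. Let $\mu_\zeta$ denote the image of $\mu$ under $x\mapsto\langle x,\zeta\rangle$.

The lines $\R\theta_{\omega|n}$ converge almost surely to a line $\R\theta(\omega)$, with $|\theta(\omega)|=1$. For independent letters $\omega_0,\omega_{-1},...$ with distribution $p$, the lines $\R\zeta_{\omega_{-n}...\omega_0}$ also converge almost surely. The distribution $\eta$ of their limit is the Furstenberg measure of the transposed matrices. We say that $\mu$ has \emph{full fibres} if
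\[ \dim\mu_\zeta=1\qquad\mbox{for $\eta$ almost all }\zeta .\]
Finally, let $\pr$ be the orthogonal projection of $\R^d$ onto the span of those coordinate axes for which $r_i$ is maximal. We call $r$ \emph{admissible} if $\pr\,\theta(\omega)\ne0$ almost surely. Equal weights are always admissible.

\begin{Thm}
Let $\mu$ be a self-affine measure with $\chi_1<\chi_2$ and with full fibres. Assume that no nonzero polynomial vanishes on $E$. Then for all admissible weights $r$ and every $y_0\in X$, $\mu$ almost every point is generic.

In particular, $\mu$ almost no point is badly approximable or Dirichlet improvable with respect to $r$.
\end{Thm}

No arithmetic assumption is made on the maps. The pieces $f_j(E)$ may overlap, and the measures $\mu_\zeta$ may be singular. Some non-degeneracy is necessary: the maps $(\frac{x_1+j}2,\frac{x_2}3)$, $j=0,1$, with equal probabilities satisfy all other assumptions, while $a_tu(x)\Z^3$ diverges for every $x\in E=[0,1]\times\{0\}$.

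The matrices $A_j$ are \emph{strongly irreducible} if they preserve no finite union of proper nonzero subspaces. They are \emph{proximal} if some $A_w$ has a simple eigenvalue whose modulus exceeds that of all other eigenvalues. With $H(p)=-\sum p_j\log p_j$, the Lyapunov dimension is
\[ \dim_L\mu=\max\Big\{\sum_{i=1}^d\beta_i\ \Big|\ 0\le\beta_i\le1,\ \sum_{i=1}^d\beta_i\chi_i\le H(p)\Big\}.\]
It is at least one if and only if $H(p)\ge\chi_1$.

\begin{Thm}
Let the $A_j$ be strongly irreducible and proximal, and let $\dim\mu=\dim_L\mu\ge1$. Then for all weights $r$ and every $y_0\in X$, $\mu$ almost every point is generic. For such matrices and $H(p)\ge\chi_1$, the assumption on dimension holds
\begin{enumerate}
\item[(i)\ ] if $d=2$ or $d=3$ and the sets $f_j(E)$ are disjoint;
\item[(ii)] for Lebesgue almost all $(b_1,...,b_m)$, if $d$ is arbitrary and all $\|A_j\|<\frac12$.
\end{enumerate}
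\end{Thm}

Our method does not decide genericity when the fibres have dimension less than one, although Proposition 9 excludes escape of mass in that case too. It also gives no rate of equidistribution, and therefore no Khintchine theorem.

Several ideas in the proof come from earlier work. Shah \cite{Sh2} used tangent directions and Ratner's theorem to prove equidistribution of expanding curves. Pointwise arguments of this type are due to Chaika and Eskin \cite{CE} and Shi \cite{Shi2}, and Shi \cite{Shi1} derived invariance from maximal entropy for measures of dimension $d$. The passage from orbits to conditional measures follows Hochman and Shmerkin \cite{HS}. Detecting invariant subsets through representations goes back to Dani and Margulis \cite{DM}; see \cite{LMMS} for a quantitative form. The particular difficulty here is that small pieces of $\mu$ are nearly contained in lines, so the usual local non-planarity estimates can fail. We overcome it in Proposition 9 by a Borel--Cantelli argument.

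Theorem 1 is proved in Section 2. Section 3 contains the proof of Theorem 2 and an application to carpets.

\section{Structure of limit measures}
Throughout this section we assume that $\chi_1<\chi_2$, that $r$ is admissible, and that no nonzero polynomial vanishes on $E$. Full fibres are needed only in Proposition 6. We fix $y_0=g_0\Gamma$ and write
\[ y_t=a_tu(\pi(\omega))y_0,\qquad \nu_T=\frac1T\int_0^T\delta_{y_t}\,dt .\]
A \emph{limit measure} of $\omega$ is a limit of $\nu_{T_i}$, tested on $C_c(X)$, with $T_i\to\infty$. It is invariant under $a_t$ and has mass at most one. We have to show that almost surely $m_X$ is the only limit measure. The letters $c,C$ denote positive constants which may change from line to line. Dependence on $\omega$ will be indicated.

We have $a_tu(x)a_{-t}=u(D_tx)$ with $D_t={\rm diag}(e^{(1+r_i)t})$. Put
\[ \kappa=1+\max_i r_i,\qquad \hth=\hth(\omega)=\frac{\pr\,\theta(\omega)}{|\pr\,\theta(\omega)|}.\]
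Then $\|D_t\|=e^{\kappa t}$ for $t\ge0$, and $D_t\hth=e^{\kappa t}\hth$.

For an integer $k\ge0$ let $w_k$ be the shortest prefix of $\omega$ with $\alpha_1(w_k)\le e^{-\kappa k}$. With $c_0=\min_j\alpha_d(j)$ we have
\begin{equation}\label{stop} c_0e^{-\kappa k}\le\alpha_1(w_k)\le e^{-\kappa k}. \end{equation}
Thus $ck\le|w_k|\le Ck$, and a word occurs at most $C$ times in the sequence $(w_k)$. The $\sigma$-algebras $\F_k$ generated by $w_k$ increase, and their atoms are cylinders. Given $\F_k$, the point $\pi(\omega)$ is distributed like $f_{w_k}(x)$ with $x$ chosen according to $\mu$. So for bounded measurable $\varphi$,
\begin{equation}\label{cond} \Ex(\varphi(y_k)\,|\,\F_k)=\int\varphi\big(u(D_kA_{w_k}x)z_k\big)\,d\mu(x),\qquad z_k=a_ku(f_{w_k}(0))y_0 .\end{equation}
The first proposition expresses the fibre structure: the magnified piece $D_kf_{w_k}(E)$ is almost contained in a segment of direction $\hth$.

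\begin{Prop} For almost every $\omega$ there is $c=c(\omega)>0$ with the following properties.
\begin{enumerate}
\item[(i)\ \ ] There are numbers $\rho_k$ with $c\le|\rho_k|\le1$ such that for large $k$
\[ \|D_kA_{w_k}-\rho_k\,\hth\,\zeta_{w_k}^{T}\|\le e^{-ck}.\]
\item[(ii)\ ] There are unit vectors $\hth_n$, depending only on $\omega|n$, such that $\min_\pm|\hth_n\pm\hth|\le e^{-cn}$ for large $n$.
\item[(iii)] Each continuous function $F\ge0$ on projective space satisfies
\[ \limsup_{N\to\infty}\frac1N\sum_{k<N}F(\zeta_{w_k})\le C\int F\,d\eta .\]
\end{enumerate}
\end{Prop}

\begin{Proof} The vector $A_w(A_j\zeta_{wj})=\alpha_1(wj)\theta_{wj}$ has length at least $c_0\alpha_1(w)$. Its component orthogonal to $\theta_w$ has length at most $\alpha_2(w)$. So the sine of the angle between $\theta_w$ and $\theta_{wj}$ is at most $\alpha_2(w)/(c_0\alpha_1(w))$. Along almost every address this ratio decays exponentially. Hence the lines $\R\theta_{\omega|n}$ converge exponentially fast. The same argument for the transposed matrices shows that the limit defining $\eta$ exists.

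(ii): Let $\hth_n$ be the normalization of $\pr\,\theta_{\omega|n}$, or a fixed unit vector if this projection vanishes.

(i): We have $\|A_w-\alpha_1(w)\theta_w\zeta_w^T\|=\alpha_2(w)$, and $e^{-\kappa k}D_k$ tends to $\pr$ exponentially fast. By (\ref{stop}) we can take $\rho_k=\pm e^{\kappa k}\alpha_1(w_k)|\pr\,\theta(\omega)|$.

(iii): Work on the two-sided Bernoulli shift $\sigma$, and let $\zeta(\omega)$ be the limit line of $\zeta_{\omega_{-n+1}...\omega_0}$. Let $\Delta_i(\omega)$ be the supremum, over $n\ge i$, of the angle between these lines and their limit. For $n\ge i$ the angle between $\zeta_{\omega|n}$ and $\zeta(\sigma^n\omega)$ is at most $\Delta_i(\sigma^n\omega)$. Since $\Ex\Delta_i\to0$, the ergodic theorem shows that the sequence $(\zeta_{\omega|n})$ is almost surely equidistributed with respect to $\eta$. Now use that $|w_k|\le Ck$ and that each word occurs at most $C$ times.
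\end{Proof}

We call $\varphi:X\to\R$ \emph{uniformly continuous} if $\sup_y|\varphi(gy)-\varphi(y)|\to0$ as $g$ tends to the identity. All functions in $C_c(X)$ have this property.

\begin{Prop} Let $\varphi$ be bounded and uniformly continuous, and let $l_k$ be integers with $0\le l_k\le k^{1/4}$. Then almost surely
\[ \frac1N\sum_{k<N}\big(\varphi(y_k)-\Ex(\varphi(y_k)\,|\,\F_{k-l_k})\big)\longrightarrow0 .\]
\end{Prop}

\begin{Proof} Fix $i\ge1$. The variable $\xi_k=\varphi(a_ku(f_{w_{k+i}}(0))y_0)$ is $\F_{k+i}$-measurable. Since $\|D_kA_{w_{k+i}}\|\le e^{-\kappa i}$, it differs from $\varphi(y_k)$ by an amount which tends to zero with $i\to\infty$, uniformly in $k$ and $\omega$. So it suffices to treat $\xi_k$.

The bounded variables $\xi_k-\Ex(\xi_k\,|\,\F_{k-l_k})$ with indices $k$ and $k'$ are orthogonal if $k'-l_{k'}\ge k+i$. The sum of the first $N$ of them therefore has second moment $O(N^{5/4})$. Chebyshev's inequality and the Borel--Cantelli lemma give the assertion when $N$ runs through the squares. Boundedness extends it to all $N$.
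\end{Proof}

\emph{Invariance along the fibres.} For a probability measure $\lambda$ on $\R$ and $\delta\neq0$ let
\[ I(\lambda,\delta)=\sup_\Phi\Big|\int\big(\Phi(\xi/\delta+1)-\Phi(\xi/\delta)\big)\,d\lambda(\xi)\Big| ,\]
where $\Phi$ ranges over functions with $|\Phi|\le1$ and Lipschitz constant at most one. We have $I\le2$. The value does not change if we replace $\delta$ by $-\delta$ or reflect $\lambda$. The next statement says that a measure of dimension one is nearly translation invariant at most scales.

\begin{Prop} If $\lambda$ has compact support and $\dim\lambda=1$, then
\[ \lim_{S\to\infty}\frac1S\int_0^SI(\lambda,e^{-s})\,ds=0 .\]
\end{Prop}

\begin{Proof} Let $H_k$ be the entropy of $\lambda$ with respect to the dyadic intervals of length $2^{-k}$. Since $\dim\lambda=1$, Fatou's lemma gives $H_k/k\to\log2$. Let $\lambda_k$ arise from $\lambda$ by spreading the mass of each such interval uniformly over the interval.

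Fix $l\ge1$. The relative entropy of $\lambda_{k+2l}$ with respect to $\lambda_k$ is
\[ \varepsilon_k=2l\log2-(H_{k+2l}-H_k)\ge0 ,\]
and the Ces\`aro means of the $\varepsilon_k$ tend to zero. By Pinsker's inequality, the densities of these two measures have $L^1$ distance at most $\sqrt{2\varepsilon_k}$.

Let $2^{-k-l-1}\le\delta\le2^{-k-l}$. Replacing $\lambda$ by $\lambda_{k+2l}$ changes the integral of each of the two terms in $I(\lambda,\delta)$ by at most $2^{1-l}$. Passing on to $\lambda_k$ changes each by at most $\sqrt{2\varepsilon_k}$. The translate of $\lambda_k$ by $\delta$ has $L^1$ distance at most $2\delta2^k\le2^{1-l}$ from $\lambda_k$. Hence
\[ I(\lambda,\delta)\le6\cdot2^{-l}+2\sqrt{2\varepsilon_k}.\]
Average over the scales, and then let $l\to\infty$.
\end{Proof}

\begin{Prop} Assume that $\mu$ has full fibres. For almost every $\omega$, all limit measures of $\omega$ are invariant under the group $N_\omega=\{u(\tau\hth)\,|\,\tau\in\R\}$.
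\end{Prop}

\begin{Proof} We apply Proposition 4 with $l_k=0$ to a countable subset of $C_c(X)$ which is dense in the supremum norm. Outside a single null set, its conclusion then holds for all functions in $C_c(X)$, with conditional expectations given by (\ref{cond}). Fix $\omega$ outside this set and outside the exceptional set of Proposition 3. We may now use test functions which depend on $\omega$.

Let $\varphi\in C_c^\infty(X)$ and $\tau\ne0$, and let $S$ be a positive integer. Put
\[ \psi(y)=\varphi(u(\tau\hth)y)-\varphi(y),\qquad \psi_S(y)=\frac1S\int_0^S\psi(a_sy)\,ds .\]
By Proposition 4, formula (\ref{cond}) and Proposition 3 (i), as $N\to\infty$,
\begin{equation}\label{line}
\begin{split}
\int\psi\,d\nu_N&=\frac1N\sum_{k<N}\psi_S(y_k)+o(1)\\
&=\frac1N\sum_{k<N}\int\psi_S\big(u(\rho_k\xi\hth)z_k\big)\,d\mu_{\zeta_{w_k}}(\xi)+o(1).
\end{split}
\end{equation}
Since $a_su(\xi\hth)=u(e^{\kappa s}\xi\hth)a_s$, we can write
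\[ \psi\big(a_su(\rho_k\xi\hth)z_k\big)=\Phi(\xi/\delta+1)-\Phi(\xi/\delta)\]
with $\Phi(\xi)=\varphi(u(\tau\xi\hth)a_sz_k)$ and $\delta=\tau e^{-\kappa s}/\rho_k$. The supremum and the Lipschitz constant of $\Phi$ are bounded in terms of $\varphi$ and $\tau$. Define
\[ F_S(\zeta)=\frac1S\int_0^SI(\mu_\zeta,e^{-\kappa s})\,ds .\]
The numbers $\log|\tau/\rho_k|$ are bounded. Hence the $k$-th integral in (\ref{line}) has modulus at most $C'(F_S(\zeta_{w_k})+1/S)$, where $C'$ depends only on $\varphi,\tau$ and $\omega$.

The function $F_S$ is continuous on projective space, because
\[ |I(\mu_\zeta,\delta)-I(\mu_{\zeta'},\delta)|\le C|\zeta-\zeta'|/|\delta| .\]
By Proposition 3 (iii), every limit measure $\nu$ satisfies
\[ \Big|\int\psi\,d\nu\Big|\le C'\Big(C\int F_S\,d\eta+\frac1S\Big).\]
The right side tends to zero for $S\to\infty$, by Proposition 5 and dominated convergence.
\end{Proof}

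\emph{Polynomials and representations.} It remains to show that limit measures lose no mass and do not charge smaller homogeneous subspaces.

By a \emph{representation} we mean a nontrivial irreducible algebraic representation of $G$ on $V=\R^q$ which is defined over $\Q$, and for which $\Gamma$ preserves $V_\Z=\Z^q$. There are countably many. For $y=g\Gamma$ put $V_y=gV_\Z$, and let $V^a$ be the subspace fixed by all $a_t$. From now on constants may depend on $V$.

For $0<i<q$, the space $\bigwedge^iV$ splits over $\Q$ into irreducible summands. We equip each summand with the projection of $\bigwedge^iV_\Z$ as its lattice. The finitely many nontrivial summands obtained in this way are said to be \emph{derived from} $V$. A nonzero decomposable vector in $\bigwedge^iV$ is not fixed by $G$, since $V$ is irreducible. So \emph{it has a nonzero projection to some derived representation.}

For a polynomial map $Q$ from $\R^d$ to a Euclidean space, let $\|Q\|_E=\max_{x\in E}|Q(x)|$. By our assumption on $E$ this is a norm. Part (ii) below adapts an argument of \cite{KLW} for self-similar measures.

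\begin{Prop} Consider polynomial maps $Q$ of bounded degree with values in a fixed Euclidean space. There are constants $0<c_1<1$ and $C,\gamma>0$ such that (i) and (ii) hold.
\begin{enumerate}
\item[(i)\ \ ] $\|Q\circ f_w\|_E\ge c_1^{|w|}\|Q\|_E$, and the derivative of $Q$ has norm at most $C\|Q\|_E$ on the convex hull of $E$.
\item[(ii)\ ] $\mu\{x\,|\ |Q(x)|<\varepsilon\|Q\|_E\}\le C\varepsilon^\gamma$ for all $\varepsilon>0$.
\item[(iii)] For each representation $V$ we have $V^a\neq V$, and there is $c>0$ with
\[ \max_{x\in E}|a_tu(x)v|\ge ce^{ct}|v|\qquad\mbox{for all }v\in V,\ t\ge0 .\]
\end{enumerate}
\end{Prop}

\begin{Proof} (i): The maps $Q$ form a finite-dimensional space, on which composition with $f_j$ is invertible and all norms are equivalent.

(ii): By the derivative bound there is an integer $s$, independent of $Q$, such that $|Q|\ge\frac12\|Q\|_E$ on $f_w(E)$ for some $w\in J^s$. Apply this to $Q\circ f_{\omega|is}$ for $i=0,...,n-1$. If $|Q(\pi(\omega))|<\frac12c_1^{ns}\|Q\|_E$, then each of the first $n$ blocks of length $s$ in $\omega$ avoids a word determined by the preceding blocks. This has probability at most $(1-\min_jp_j^s)^n$.

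(iii): Let $V^+$ be the sum of the eigenspaces of $a_1$ with eigenvalue greater than one, and let $P^+$ be the projection onto $V^+$ along the other eigenspaces. We first show that all vectors fixed by $U=u(\R^d)$ lie in $V^+$.

The fixed space of $U$ is spanned by weight vectors of the diagonal group. Let $v_0$ be one of them, and let $Y_{ij}$ denote the matrix units. By the representation theory of $\mathfrak{sl}_2$, the element $Y_{ii}-Y_{d+1,d+1}$ multiplies $v_0$ by an integer $n_i\ge0$, and $n_i=0$ implies $Y_{d+1,i}v_0=0$. The $Y_{i,d+1}$ and $Y_{d+1,i}$ generate the Lie algebra of $G$, so not all $n_i$ vanish. Hence $a_1$ multiplies $v_0$ by $\exp(\sum r_in_i)>1$.

For $v\ne0$ the span of $Uv$ contains a nonzero vector fixed by $U$. Thus $V^+\neq\{0\}$, and the polynomial map $x\mapsto P^+u(x)v$ is not zero. So $\max_{x\in E}|P^+u(x)v|$ is a norm on $V$, and the estimate follows.
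\end{Proof}

We shall use the non-divergence theorem of Kleinbock and Margulis \cite{KM}, in the version for metric spaces given in \cite[Theorem 2.2]{Kl}. With the usual ultrametric, $J^\infty$ is a Besicovitch space whose balls are cylinders, and $\P$ is doubling. In this setting the theorem reads as follows.\smallskip

\emph{Let $h:J^\infty\to\SL_q(\R)$ be continuous. Suppose that for each nonzero decomposable ${\bf v}\in\bigwedge^i\Z^q$, $0<i<q$, the function $F(\omega)=|h(\omega){\bf v}|$ satisfies $\max F\ge1$ and
\[ \P\{\omega\in[w]\,|\ F(\omega)<\varepsilon\max_{[w]}F\}\le C\varepsilon^\gamma\,\P[w]\]
for all words $w$ and all $\varepsilon>0$. Then $h(\omega)\Z^q$ contains a nonzero vector shorter than $\varepsilon$ with probability at most $C'\varepsilon^\gamma$, where $C'$ depends only on $C,\gamma,q$ and $p$.}\smallskip

If $h(\omega)$ is a polynomial in $\pi(\omega)$, the displayed condition follows from Proposition 7 (ii) applied to $Q\circ f_w$. The constants depend only on the degree and on $q$. This is the reason for working with cylinders instead of Euclidean balls.

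For a proper subspace $W$ of a representation $V$ and $0\le\delta\le R$, let
\[ B_V(W,R,\delta)=\{y\in X\,|\ \mbox{some }v\in V_y\setminus\{0\}\mbox{ has }|v|\le R,\ \dist(v,W)\le\delta\}.\]
For a word $w$ and $t\ge0$, let
\[ M_V(w,t)=\inf_{\bf v}\ \max_{x\in f_w(E)}|a_tu(x)g_0{\bf v}| ,\]
where ${\bf v}$ ranges over the nonzero decomposable vectors of $\bigwedge^iV_\Z$ with $0<i<q$.

\begin{Prop} For each representation $V$ there are $c,C,\gamma>0$ with the following properties.
\begin{enumerate}
\item[(i)\ ] $M_V(w,t)\ge c^{|w|+1}e^{ct}$.
\item[(ii)] If $0<\delta\le R$ and $M_V(w,t)\ge R/\delta$, then for every proper subspace $W$
\[ \P\big(y_t\in B_V(W,R,\delta)\ \big|\ [w]\big)\le C(R^{q-1}\delta)^\gamma .\]
\end{enumerate}
\end{Prop}

\begin{Proof} (i): Project ${\bf v}$ to a nonzero lattice vector of a derived representation, and apply Proposition 7 (i) and (iii).

(ii): We may enlarge $W$ to a hyperplane. Put $\lambda=(\delta/R)^{1/q}$. Let $L\in\SL_q(\R)$ multiply $W$ by $\lambda$ and $W^\perp$ by $\lambda^{1-q}$. If $|v|\le R$ and $\dist(v,W)\le\delta$, then $|Lv|\le2(R^{q-1}\delta)^{1/q}$. On the other hand, $|L{\bf v}|\ge\lambda^q|{\bf v}|=(\delta/R)|{\bf v}|$ on all exterior powers. Hence the non-divergence theorem applies to the map
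\[ h(\omega)=L\,a_t\,u(f_w(\pi(\omega)))\,g_0 \]
acting on $V$. We use it with $\varepsilon=3(R^{q-1}\delta)^{1/q}$ and rename the exponent.
\end{Proof}

The bound (i) is useful only when $|w|$ is a small multiple of $t$, whereas Proposition 4 requires words almost as long as $w_k$. The next proof closes this gap. A lattice vector which stays bounded along a long fibre must be almost fixed by $N_\omega$, and this is a rare event.

\begin{Prop} For almost every $\omega$, each limit measure $\nu$ of $\omega$ is a probability measure, and for each representation $V$
\begin{equation}\label{avoid} \nu\{y\,|\ V_y\cap V^a\neq\{0\}\}=0 .\end{equation}
\end{Prop}

\begin{Proof} Fix $V$ and put $l=l_k=\lfloor k^{1/4}\rfloor$. The main step is to show that
\begin{equation}\label{Minf} M_V(w_{k-l},k)\longrightarrow\infty\qquad\mbox{almost surely as }k\to\infty .\end{equation}

\emph{Exceptional events.} Let $V'$ be derived from $V$, of dimension $q'$. For $x\in\R^d$ let $\mathfrak u(x)$ be the derivative of $s\mapsto u(sx)$ at $s=0$, acting on $V'$. It depends linearly on $x$. The operators $\mathfrak u(x)$ with $|x|=1$ are nonzero, and they are conjugate under the compact group ${\rm SO}(d)\subset G$. Therefore
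\begin{equation}\label{ker} \dist(v,\ker\mathfrak u(x))\le C|\mathfrak u(x)v|\qquad\mbox{for }|x|=1,\ v\in V'.\end{equation}
Put $n=\lfloor\sqrt k\rfloor$ and $W_k=\ker\mathfrak u(\hth_n)$. This is a proper subspace which depends only on $\omega|n$. Consider the event
\begin{equation}\label{bad} y_k\in B_{V'}(W_k,\,l,\,e^{-l}).\end{equation}
For large $k$, Proposition 8 (i) gives $M_{V'}(w,k)\ge le^l$ for all $w\in J^n$. We condition on $\omega|n$ and apply Proposition 8 (ii). It shows that (\ref{bad}) has probability at most $C(l^{q'-1}e^{-l})^\gamma$. This is summable in $k$. By the Borel--Cantelli lemma, almost surely (\ref{bad}) occurs only for finitely many pairs $(k,V')$.

\emph{Vectors which stay bounded along a fibre.} Fix such an $\omega$ for which Proposition 3 also holds, and fix $M>0$. Suppose that $k$ is large and $M_V(w,k)<M$, where $w=w_{k-l}$. Then some derived representation $V'$ contains a vector $v'\in V'_\Z\setminus\{0\}$ with
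\[ |a_ku(x)g_0v'|\le CM\qquad\mbox{for all }x\in f_w(E).\]
Write $\pi(\omega)=f_w(x_0)$ with $x_0\in E$, and put $v=a_ku(\pi(\omega))g_0v'\in V'_{y_k}$. The polynomial map
\[ Q(x)=a_ku(f_w(x))g_0v'=u\big(D_kA_w(x-x_0)\big)v \]
satisfies $\|Q\|_E\le CM$. We evaluate $Q$ and its derivative in direction $\zeta_w$ at $x_0$. Proposition 7 (i) gives
\[ |v|\le CM,\qquad|\mathfrak u(D_kA_w\zeta_w)v|\le CM .\]
Since $D_k=D_lD_{k-l}$, Proposition 3 (i) yields
\[ |e^{-\kappa l}D_kA_w\zeta_w-\rho_{k-l}\hth|\le e^{-c(\omega)(k-l)}.\]
Together with Proposition 3 (ii) and (\ref{ker}) we obtain
\[ \dist(v,W_k)\le C(\omega)M\big(e^{-\kappa l}+e^{-c(\omega)(k-l)}+e^{-c(\omega)n}\big).\]
For large $k$ the right side is at most $e^{-l}$, because $\kappa>1$ and $l/n\to0$. Also $|v|\le l$ for large $k$. Thus (\ref{bad}) occurs. This is possible only for finitely many $k$, and (\ref{Minf}) is proved.

\emph{Frequency of visits.} Let $W=\{0\}$ or $W=V^a$, and let $0<\delta\le R$ be rational. Choose a continuous function $\Psi:V\to[0,1]$ which equals one where $|v|\le R$ and $\dist(v,W)\le\delta$, and which vanishes unless $|v|\le2R$ and $\dist(v,W)\le2\delta$. Then
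\[ \varphi(y)=\sup\{\Psi(v)\,|\ v\in V_y\setminus\{0\}\}\]
is bounded and uniformly continuous. By (\ref{Minf}) and Proposition 8 (ii), almost surely
\[ \Ex(\varphi(y_k)\,|\,\F_{k-l})\le C(R^{q-1}\delta)^\gamma\qquad\mbox{for all large }k.\]
By Proposition 4, the set of $k$ with $y_k\in B_V(W,R,\delta)$ has upper density at most $C(R^{q-1}\delta)^\gamma$. The maps $a_s$ with $0\le s\le1$ preserve $W$ and distort distances by a bounded factor. So we can pass to continuous time: almost surely, for all $0<\delta\le R$,
\begin{equation}\label{freq} \limsup_{T\to\infty}\nu_T(B_V(W,R,\delta))\le C(R^{q-1}\delta)^\gamma .\end{equation}

First take $V=\R^{d+1}$, $W=\{0\}$ and $R=1$. The complement of $B_V(\{0\},1,\delta)$ is relatively compact by Mahler's criterion. So (\ref{freq}) with $\delta\to0$ shows that each limit measure $\nu$ has mass one.

Next let $V$ be arbitrary. For $0<\delta\le1$, the set $B_V(V^a,R,0)$ lies in the interior of $B_V(V^a,R+1,\delta)$. By (\ref{freq}) it has $\nu$-measure zero. The union over $R=1,2,...$ gives (\ref{avoid}).
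\end{Proof}

\noindent\emph{Proof of Theorem 1.} Let $\omega$ satisfy the conclusions of Propositions 6 and 9, and let $\nu$ be a limit measure of $\omega$. It is a probability measure which is invariant under $a_t$ and under $N=N_\omega$. The flow $a_t$ normalizes $N$.

Let $\mathfrak g$ be the adjoint representation, with the lattice of integer matrices of trace zero. For $y\in X$ let $\mathfrak l_y$ be the smallest subspace of $\mathfrak g$ which is spanned by vectors of the lattice $\mathfrak g_y$ and contains the Lie algebra of $N$. By Ratner's theorem \cite{Ra}, the $N$-orbit of $y=g\Gamma$ is equidistributed in a closed orbit $gH\Gamma/\Gamma$, where $H\supset g^{-1}Ng$ is connected. The Lie algebra of $H$ is defined over $\Q$ by \cite[Proposition 3.2]{Sh1}. Thus $\mathfrak l_y=\mathfrak g$ implies that the $N$-orbit of $y$ is equidistributed with respect to $m_X$.

Fix $0<i<\dim\mathfrak g$ and consider the set $X_i$ of all $y$ with $\dim\mathfrak l_y=i$. For $y\in X_i$ let $\pm{\bf v}(y)$ be the generators of $\bigwedge^i(\mathfrak l_y\cap\mathfrak g_y)$. These objects depend measurably on $y$, since there are only countably many rational subspaces. As $a_t$ normalizes $N$, the set $X_i$ is invariant and
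\[ {\bf v}(a_ty)=\pm a_t{\bf v}(y).\]
By Poincar\'e recurrence, for $\nu$ almost every $y\in X_i$ the vectors $a_t{\bf v}(y)$ stay bounded along a sequence $t\to+\infty$ and along a sequence $t\to-\infty$. Since the $a_t$ are diagonalizable with positive eigenvalues, ${\bf v}(y)$ is fixed by them. Its projection to some representation $V$ derived from $\mathfrak g$ is then a nonzero element of $V_y\cap V^a$. By (\ref{avoid}), $\nu(X_i)=0$.

So $\nu$ almost every $N$-orbit is equidistributed with respect to $m_X$. Since $\nu$ is $N$-invariant, dominated convergence gives $\nu=m_X$. This holds for every limit measure of $\omega$. Hence $\pi(\omega)$ is generic. {\ \hfill $\Box$\medskip}

\section{Measures with full fibres}
We now verify the assumptions of Theorem 1, first for irreducible systems and then for carpets.\smallskip

\noindent\emph{Proof of Theorem 2. Exponents and weights.} For strongly irreducible and proximal matrices, the theorem of Guivarc'h and Raugi gives $\chi_1<\chi_2$. The distribution of $\R\theta(\omega)$ is a stationary measure on projective space. By strong irreducibility it vanishes on proper projective subspaces. Both facts can be found in \cite[Chapter III]{BL}. So all weights are admissible.

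\emph{No polynomial vanishes on $E$.} Let $Z$ be the Zariski closure of $E$. We have $f_j(Z)\subset Z$, and equality holds since descending chains of algebraic sets stabilize. So the algebraic group $H$ of affine maps which preserve $Z$ contains all $f_j$.

The translations in $H$ form a subspace of $\R^d$ which is invariant under the $A_j$. If it is nonzero, it equals $\R^d$, and then $Z=\R^d$. Otherwise $H$ is isomorphic to the group of its linear parts. That group acts irreducibly, so $H$ is reductive. View the affine maps as linear maps of $\R^{d+1}$. Then $\R^d\times\{0\}$ has an invariant complement, which yields a common fixed point of the $f_j$. This contradicts $\dim\mu\ge1$.

\emph{The fibres are full.} We use the Ledrappier--Young formula for self-affine measures \cite{BaK}, in the general form due to Feng \cite[Theorems 1.3 and 1.4]{Fe}. It provides numbers $\beta_1,...,\beta_d\in[0,1]$ with
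\[ \dim\mu=\sum\beta_i,\qquad\sum\beta_i\chi_i\le H(p),\]
such that $\dim\mu_\zeta=\beta_1$ for $\eta$ almost all $\zeta$ when $\chi_1<\chi_2$.

Suppose $\beta_1<1$. Since $\dim\mu\ge1$, there is $i>1$ with $\beta_i>0$. Decrease $\beta_i$ by a small $\varepsilon$ and increase $\beta_1$ by $\varepsilon\chi_i/\chi_1>\varepsilon$. This preserves the constraints and increases the sum, which contradicts $\dim\mu=\dim_L\mu$. Hence $\beta_1=1$, and Theorem 1 applies.

\emph{The two cases.} The equality $\dim\mu=\dim_L\mu$ in case (i) was proved by B\'ar\'any, Hochman and Rapaport \cite{BHR} for $d=2$, and by Rapaport \cite{Rap} for $d=3$. In case (ii) it is due to Jordan, Pollicott and Simon \cite{JPS}. {\ \hfill $\Box$\medskip}

Each further case of the dimension formula enlarges the scope of Theorem 2. See \cite{HR} for planar systems with overlaps, and \cite{LPZ} for recent work in arbitrary dimension.

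We finish with the carpets of Bedford, McMullen, Gatzouras and Lalley, which were the setting of \cite{BK}. Let $A_j={\rm diag}(\lambda_j,\lambda_j')$ with $0<\lambda_j'<\lambda_j<1$. Assume that the rectangles $f_j([0,1]^2)$ lie in the unit square and have disjoint interiors. Assume also that they are arranged in columns: their projections to the first axis are equal or have disjoint interiors, and these projections cover $[0,1]$.

\begin{Prop} Suppose that some column contains at least two rectangles, and that the total probability of each column equals its width. Then for all weights with $r_1\ge r_2$ and every $y_0\in X$, $\mu$ almost every point is generic.
\end{Prop}

\begin{Proof} We have $\chi_1<\chi_2$ and can take $\theta_w=\zeta_w=(1,0)$ for all $w$. So the weights are admissible. The measure $\mu_{(1,0)}$ is Lebesgue measure on $[0,1]$, and thus the fibres are full.

For Lebesgue almost every $x_1\in[0,1]$, a column with two rectangles occurs infinitely often in the column address of $x_1$. The vertical line through $x_1$ then meets arbitrarily many rectangles of one generation. It meets $E$ in each of them, because $E$ projects onto $[0,1]$. So it contains infinitely many points of $E$. A polynomial which vanishes on $E$ must vanish on all these lines, and hence is zero. Now Theorem 1 applies.
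\end{Proof}

For example, choose independent digit pairs $(i_n,j_n)$ equal to $(0,0)$, $(0,2)$, $(1,1)$ with probabilities $\frac14,\frac14,\frac12$. Almost surely, the vector $(\sum i_n2^{-n},\sum j_n3^{-n})$ is neither badly approximable nor Dirichlet improvable in the classical sense. This complements the work of Das, Fishman, Simmons and Urba\'nski \cite{DFSU}, who showed that in many carpets the badly approximable points have full Hausdorff dimension.

When the horizontal marginal has dimension less than one, Proposition 9 still holds but the proof of Proposition 6 does not apply. This is the case for the measure of maximal dimension on a Bedford--McMullen carpet with unequal column counts. We expect genericity there as well, but have not proved it.

\end{document}
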